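\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,tcolorbox}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Construction}
\newtheorem{ach}[thm]{Achtung!}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem*{structure*}{Structure}
\newcommand\ca{\mathcal A}
\newcommand\ck{\mathcal K}
\newcommand\Lin{\mathsf{Lin}}
\newcommand\tp{\operatorname{tp}}
\newcommand\ext{\operatorname{ext}}
\newcommand\ind{\mathrel{\downarrow}}
\newcommand\nind{\mathrel{\not\downarrow}}

\title{Eventual categoricity without underlying sets}
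\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shelah's eventual categoricity conjecture for all accessible categories with directed colimits whose arrows are monomorphisms, assuming Jensen's principle $\square_\rho$ for arbitrarily large $\rho$. This assumption holds in $L$, and more generally whenever $0^\sharp$ does not exist. We require no amalgamation, no tameness, and no forgetful functor to sets or to metric spaces. The square principle is used once, to show that independence is preserved by directed colimits. In ZFC alone we show that categoricity in arbitrarily large sizes yields an Ehrenfeucht--Mostowski functor with unique amalgams in every finite dimension.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{General setting}
The size of an object of an accessible category can be read from its presentability rank. Categoricity is therefore a property of the category alone, and Beke and Rosick\'y \cite{BR} proposed to study Shelah's conjecture in these terms. Whether eventual categoricity holds in the presence of directed colimits is part of \cite[Question 7.1(2)]{Vas}. It is also the problem which motivated Di Liberti's work on the Scott adjunction. The last chapter of \cite{DL} states it as a conjecture for \emph{nice} accessible categories with directed colimits, leaving open what nice should mean. We show that, in the constructible universe and in many others, it is enough that all arrows are monomorphisms.

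These categories include abstract elementary classes (AECs) and metric AECs. In general they have no faithful functor to sets preserving directed colimits, as Hilbert spaces and linear isometries show \cite{LRV}. By the Toolbox of \cite{DL}, the unit of the Scott adjunction is then not even faithful. The practical difficulty is that the colimit of a chain can have elements which belong to no stage, and there is no metric by which the stages approximate them.

\subsection*{Literature}
For AECs the conjecture was proved by Shelah and Vasey \cite{SV} from strongly compact cardinals, or from amalgamation and a weak form of GCH. A recent preprint of OpenAI \cite{OAI} proves it for AECs in ZFC, by an argument which uses throughout that elements have finite supports. Esp\'indola \cite{Esp} has announced the conjecture for accessible categories with directed colimits under the singular cardinal hypothesis. We use no result of these three works.

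We do borrow ideas. The following come from the outline of \cite{OAI}: comparing two categoricity cardinals to obtain purity, which avoids the gap described in \cite{BV}; testing types at closure points of countable cofinality; iterating extensions controlled by a mark; and counting along a tree which remembers only boundary maps. Trading cardinality for dimension is Shelah's method \cite{Sh}. The construction along a non-reflecting stationary set is modelled on that of almost free algebras \cite{EM}.

\subsection*{Main results and structure of the paper}\

\begin{tcolorbox}
\begin{thm*}[Thm. \ref{main}, Eventual categoricity]
Assume $\square_\rho$ for arbitrarily large $\rho$. Let $\ca$ be an accessible category with directed colimits whose arrows are monomorphisms. If $\ca$ is categorical in arbitrarily large sizes, then it is categorical in all sufficiently large sizes.
\end{thm*}
\end{tcolorbox}

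It follows that categoricity in a single sufficiently large size is enough (Cor. \ref{uniform}).

\begin{structure*}
Sec. \ref{background} fixes the language. Sec. \ref{promenade} presents the ZFC part of the argument, which produces one \emph{standard} object in each large size and shows that standard objects amalgamate. Sec. \ref{independence} introduces independence and proves its continuity. Sec. \ref{primes} builds prime cubes, by applying the previous sections to a sequence of new categories. Sec. \ref{categoricity} shows that every sufficiently large object is standard. The longer proofs for Sec. \ref{promenade} are collected in the Toolbox (Sec. \ref{toolbox}), which does not depend on Secs. \ref{independence}--\ref{categoricity}.
\end{structure*}

\section{Background}\label{background}

\begin{ach}
Throughout, $\ca$ is an accessible category with directed colimits whose arrows are monomorphisms. We often treat an arrow as an inclusion. The word \emph{over} means \emph{fixing pointwise}.
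\end{ach}

\begin{defn}[Size, good categories]
The size $|M|$ of an object is the least infinite $\nu$ such that $M$ is $\nu^+$-presentable. The category $\ca$ is categorical in $\nu$ if it has exactly one object of size $\nu$ up to isomorphism. We call $\ca$ \emph{good} if it is categorical in arbitrarily large sizes.
\end{defn}

\begin{rem}[Elements]
Let $\ca$ be $\mu_0$-accessible, let $\mathcal C$ be a skeleton of its $\mu_0$-presentable objects, and let $\mu\geq\mu_0$ bound the number of arrows of $\mathcal C$. An \emph{element} of $M$ is an arrow $C\to M$ with $C\in\mathcal C$. A $\theta$-\emph{tuple} is a family of at most $\theta$ elements, where always $\theta\geq\mu$. We freely use the following consequences of \cite[Secs. 3--4]{BR}.

Arrows act injectively on elements and are determined by this action. An arrow factors through a subobject if its elements do. For $\nu\geq\mu$, we have $|M|\leq\nu$ if and only if $M$ is the colimit of a directed diagram of at most $\nu$ objects of $\mathcal C$, and then $M$ has at most $\nu^\mu$ elements. Any $\nu$ elements lie in a subobject of size at most $\nu$. An element of a directed colimit comes from the colimit of a directed subdiagram of cardinality at most $\mu$. The colimit of a directed family of subobjects is a subobject. Finally, a conservative functor between such categories which preserves directed colimits preserves all large enough sizes.
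\end{rem}

\begin{defn}[Blueprints and patterns]
Let $\Lin$ be the category of linear orders and embeddings. A \emph{blueprint} is a functor $\Psi:\Lin\to\ca$ preserving directed colimits. A \emph{support} of a tuple $a$ in $\Psi(I)$ is a set $S\subseteq I$ with $a\subseteq\Psi(S)$. Every $\theta$-tuple has a support of cardinality at most $\theta$. The \emph{pattern} of $(a,S)$ is the isomorphism class of the order $S$ together with the tuple $a$ of $\Psi(S)$. We usually leave $S$ implicit.
\end{defn}

\begin{rem}[Ehrenfeucht--Mostowski functors]\label{EMf}
If $\ca$ has a proper class of isomorphism types, it has a faithful blueprint \cite[2.6, 2.7]{LR}. Faithful blueprints preserve large enough sizes \cite[4.4]{BR}. We fix one, $E$, and increase $\mu$ so that $|E(I)|=|I|$ whenever $|I|\geq\mu$.
\end{rem}

\begin{lem}[Extraction, after \cite{Mor}]\label{extract}
Let $\Delta$ be a small diagram of blueprints and natural transformations. If its evaluation $\Delta(\Theta)$ has a cocone for every ordinal $\Theta$, then $\Delta$ has a cocone in the category of blueprints.
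\end{lem}
\begin{proof}
In the vertex of a cocone on $\Delta(\Theta)$ choose subobjects $W_u$, for finite $u\subseteq\Theta$, increasing with $u$ and containing the image of $\Delta(u)$. Their sizes can be bounded independently of $\Theta$, so we may take them from a fixed set of objects. Colour $u$ by the arrows $W_v\to W_u$, for $v\subseteq u$, and the cocone $\Delta(u)\to W_u$. By the Erd\H{o}s--Rado theorem and Replacement, choose a colour for each arity in turn, so that any finitely many of the chosen colours admit arbitrarily large homogeneous sets. These colours define a functor on finite orders with the required cocone. Extend it by directed colimits.
\end{proof}

\begin{notation}[Closed cardinals]
Accessible categories and blueprints are coded by sets. In the Toolbox finitely many bounds are defined by Replacement, uniformly in such codes. Fix $m$ so large that these definitions are absolute to every $V_\chi\prec_{\Sigma_m}V$. A cardinal $\chi$ is \emph{closed} if it is a strong limit of cofinality $\omega$ with $V_\chi\prec_{\Sigma_m}V$. We always take it above the ranks of the codes under discussion. \emph{At scale} $\chi$, a set is \emph{small} if its cardinality is less than $\chi$.

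Let $C_0$ be the class of closed cardinals, and let $C_{k+1}$ consist of the members of $C_k$ which are limits of members of $C_k$. The intersection of all $C_k$ is a proper class.
\end{notation}

\begin{notation}[Cubes]
We write $n$ also for $\{1,\dots,n\}$. An $n$-\emph{cube} is a diagram $(A_s)_{s\subseteq n}$. Its \emph{bottom} is $A_\emptyset$, its \emph{top} is $A_n$, and its \emph{boundary} is its restriction to the proper subsets of $n$. A cube of sets is \emph{strict} if $S_s\cap S_t=S_{s\cap t}$ and the $S_s$ are distinct.
\end{notation}

\section{Promenade}\label{promenade}

From now on $\ca$ is good. Everything in this section is a theorem of ZFC.

\subsection{Types}
For a $\theta$-tuple $a$ in $M$, let $\ext_\theta(a,M)$ be the set of isomorphism classes of pairs $(B,b)$, with $|B|\leq\theta$, for which some arrow $B\to M$ sends $b$ to $a$. An arrow is $\theta$-\emph{pure} if it preserves $\ext_\theta$ of every $\theta$-tuple.

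\begin{thm}[Purity and types; proved in \ref{tpurity}]\label{purity}
For every $\theta$ there is $h(\theta)$ such that all arrows whose domain has size at least $h(\theta)$ are $\theta$-pure. Moreover, at a closed scale $\chi$, each small tuple $a$ in an object of size at least $\chi$ has a \emph{type} $\tp(a)$, independent of $\chi$, with the following properties.
\begin{enumerate}
\item Arrows preserve types. In $E(I)$ the pattern determines the type.
\item If $\tp(a)=\tp(a')$, then for every small $b$ there is $b'$ with $\tp(ab)=\tp(a'b')$. It can be found in any subobject which contains $a'$ and whose size exceeds a bound below $\chi$ depending on $|ab|$.
\item The objects of size $\chi$ are isomorphic. Small tuples in them have the same type if and only if an isomorphism carries one to the other.
\item Over a small set of cardinality $\rho\geq2$ there are at most $\rho^\sigma$ types of $\sigma$-tuples.
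\end{enumerate}
\end{thm}

\begin{defn}[Elementary maps and tame sets]
Work at scale $\chi$. A map between sets of elements is \emph{elementary} if it preserves the types of small tuples. A set $D$ is \emph{tame} if for every $\sigma<\chi$ there is $\theta<\chi$ with the following property. Every small subset of $D$ lies in a small $D'\subseteq D$ such that two $\sigma$-tuples with the same type over every $\theta$-tuple of $D'$ have the same type over $D'$.
\end{defn}

Tameness is preserved by elementary maps and by adding a small set. Below we also allow linear orders whose points are labelled by a fixed finite set. Such an order is $\theta$-\emph{dense} if every labelled order of cardinality $\theta$ embeds between any two of its points.

\begin{lem}[Tameness; proved in \ref{ttame}]\label{tame}
Let $\Psi$ be a blueprint on labelled orders with values in cubes of $\ca$, and let $D(J)$ be the union of some specified vertices of $\Psi(J)$. If $J$ is $\theta$-dense for all $\theta<\chi$ and the top of $\Psi(J)$ has size $\chi$, then $D(J)$ is tame.
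\end{lem}

\begin{lem}[Extension; proved in \ref{ttame}]\label{extension}
Let $I,I'$ be orders of cardinality $\chi$ with convex subsets $K,K'$ of cardinality $\chi$. Let $D\subseteq E(I\setminus K)$ be tame, and suppose it is the union of a small set and finitely many subobjects of size $\chi$. Then every elementary map $f:D\to E(I'\setminus K')$ extends to an isomorphism $E(I)\cong E(I')$.
\end{lem}

Every object of size $\chi$ has the form $E(I)$, and a convex set can be appended to $I$. So if $D\subseteq T$ is as in the lemma, $f:D\to W$ is elementary and $|T|=|W|=\chi$, then $f$ extends to an isomorphism between extensions of $T$ and $W$ of size $\chi$.

\subsection{Standard objects}
Fix a closed $\chi$ and put $\|I\|=|I|+\chi$.

\begin{thm}[Uniqueness of cubes; proved in \ref{tcubes}]\label{cubes}
There is a faithful blueprint $\Phi$ with $|\Phi(I)|=\|I\|$ and the following property. Let $(S_s)$ and $(S'_s)$ be strict $n$-cubes of subsets of two linear orders, with all $\|S_s\|$ and $\|S'_s\|$ equal. Then every isomorphism between the boundaries of $(\Phi(S_s))$ and $(\Phi(S'_s))$ extends to the tops.
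\end{thm}

The orders will play no further role, and we write $I+P$ for a disjoint union with any order extending the given ones.

\begin{cor}[Adding coordinates]\label{adding}\
\begin{enumerate}
\item An isomorphism $\Phi(I)\cong\Phi(I')$ extends to $\Phi(I+F)\cong\Phi(I'+F)$, carrying $\Phi(I+F_0)$ onto $\Phi(I'+F_0)$ for all $F_0\subseteq F$.
\item Let $\|B\cap C\|=\|B\|$. An isomorphism $\Phi(W)\cong\Phi(W')$ over $\Phi(B)\cup\Phi(C)$ extends to $\Phi(W+F)\cong\Phi(W'+F)$ over $\Phi(B+F)\cup\Phi(C+F)$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), use the theorem inductively on the finite subsets of $F$.

For (2) we may add one point $x$ at a time. Choose continuous chains $W_\xi,W'_\xi$ exhausting $W,W'$, matched by the isomorphism and with a common trace $C_\xi$ on $C$. Arrange that $B\subseteq W_0\cap W_0'$, that $\|W_0\|=\|B\|$ and $\|W_{\xi+1}\|=\|W_\xi\|$, and that $\|C_\xi\|=\|W_\xi\|$ as long as $C_\xi\neq C$. Extend to $\Phi(W_\xi+x)$ by induction. At stage $0$ the map is prescribed on $W_0$, $B+x$ and $C_0+x$. At stage $\xi+1$ it is prescribed on $W_{\xi+1}$, $W_\xi+x$ and $C_{\xi+1}+x$. Discard any of these sets which is contained in another. Unless there is nothing left to do, the remaining sets and their intersections form the boundary of a cube as in the theorem.
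\end{proof}

\begin{defn}[Standard objects and free arrows]
An object is \emph{standard} if it is isomorphic to some $\Phi(I)$. An arrow is \emph{free} if it is isomorphic to an inclusion $\Phi(I)\to\Phi(I+P)$ with $P\neq\emptyset$. A \emph{coordinate chain} is one isomorphic to $(\Phi(I_\alpha))$ for a continuous chain of sets $I_\alpha$.
\end{defn}

There is one standard object in each size $\nu\geq\chi$. Two free extensions of $A$ of the same size are isomorphic over $A$. A continuous chain with free steps is a coordinate chain.

\begin{thm}[Amalgamation; proved in \ref{tap}]\label{ap}
Let $A\to B$ be any arrow between standard objects. Then $|A|\leq|B|$, and the composite with any free arrow $B\to C$ is free. In particular, standard objects have the amalgamation property.
\end{thm}

For tuples of any length in standard objects, we write $a\equiv a'$ if they are identified in a common standard extension. For tuples which are small at a closed scale, this means that they have the same type.

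\section{Independence}\label{independence}

\subsection{The calculus}

\begin{defn}[Independence]
Let $A\subseteq W$ be standard and let $B,C$ be sets of elements of $W$. We write $B\ind_AC$ if some arrow $W\to\Phi(I+P+F+R)$ sends $A$ onto $\Phi(I)$, $B$ into $\Phi(I+P)$ and $C$ into $\Phi(I+F)$.
\end{defn}

This relation is symmetric and monotone in $B$ and $C$. It is unchanged when $W$ is enlarged, by Thm. \ref{ap}. The coordinates on $A$ can be prescribed, by Cor. \ref{adding}(1).

\begin{prop}\label{calculus}
All bases below are standard.
\begin{enumerate}
\item (Existence) Two standard extensions of $A$ have an amalgam in which they are independent over $A$.
\item (Uniqueness) If $B\ind_AC$, $B'\ind_AC'$, $B\equiv_AB'$ and $C\equiv_AC'$, then $BC\equiv_AB'C'$.
\item (Transitivity) For $A\subseteq B$, we have $C\ind_AB\cup Y$ if and only if $C\ind_AB$ and $C\ind_BY$.
\item (Pushing) If $C\ind_AB$ and $B\cup C$ has fewer than $|A|$ elements, there is $C'\subseteq A$ with $C'\equiv_BC$. In particular $B\cap C\subseteq A$ whenever $B\ind_AC$.
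\item (Local character) Let $(A_\xi\subseteq B_\xi)_{\xi<\nu^+}$ be continuous chains of standard objects of size $\nu$ with free steps. Then $A_{\xi+1}\ind_{A_\xi}B_\xi$ for a club of $\xi$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) follows from Thm. \ref{ap}. For (2), the same theorem gives, after enlarging $P$, an automorphism of $\Phi(I+P)$ over $\Phi(I)$ taking $B$ to $B'$. Extend it over $\Phi(I+F)$ by Cor. \ref{adding}(2), and then treat $C$ in the same way.

For (3), by uniqueness it suffices to find one $C'\equiv_AC$ with $C'\ind_AB\cup Y$ and $C'\ind_BY$. Write $A=\Phi(I)$, $B=\Phi(J)$ and $Y\subseteq\Phi(J+P)$, and take $F$ much larger than all these data. Then $\Phi(J+F)\cong\Phi(I+F')$ over $A$, and this isomorphism extends to an arrow $\Phi(J+P+F)\to\Phi(I+F'+P')$. The image of $\Phi(J+P)$ has a support missing a large set $F''\subseteq F'$. Choose $C'$ in $\Phi(I+F'')$.

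For (4), replace the part of the support of $C$ which lies in $F$ by unused points of $I$, and apply uniqueness. For (5), write $A_\xi=\Phi(I_\xi)$ and $I=\bigcup I_\xi$. Embed the colimit of the $B_\xi$ in $\Phi(I+P)$ over $\Phi(I)$. For a club of $\xi$ we have $B_\xi\subseteq\Phi(I_\xi+P)$.
\end{proof}

\begin{rem}[Small bases]\label{smallbase}
Let $B$ have size $\nu\geq\chi$ and let $N$ be standard. Taking supports gives a standard $N_0\subseteq N$ of size at most $\nu$ with $B\ind_{N_0}N$, and $N_0$ can contain any prescribed subobject of size at most $\nu$. Hence if $A\subseteq N$, $|A|\leq\nu$ and $B\nind_AN$, then $B\nind_AN_0$ for such an $N_0$.
\end{rem}

\subsection{Continuity}

\begin{ach}
From here to the end of Sec. \ref{categoricity} we assume $\square_\rho$ for arbitrarily large $\rho$. We use only the following consequence \cite{Dev}. For each regular $\delta$ there are arbitrarily large $\rho$ with a stationary set $S\subseteq\rho^+$ of ordinals of cofinality $\delta$, such that every limit ordinal below $\rho^+$ has a closed cofinal subset disjoint from $S$.
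\end{ach}

\begin{thm}[Continuity]\label{continuity}
Let $(A_\alpha)_{\alpha\leq\delta}$ and $(B_\alpha)_{\alpha\leq\delta}$ be coordinate chains in a standard object $W$, with $A_\alpha\subseteq B_\alpha$ and $|A_\alpha|=|B_\alpha|$. Let $C$ be standard with $A_\delta\subseteq C\subseteq W$. If $C\ind_{A_\alpha}B_\alpha$ for all non-limit $\alpha\leq\delta$, then this holds for all $\alpha\leq\delta$.
\end{thm}
\begin{proof}
We induct on $\delta$. So we may assume that $\delta$ is a regular cardinal and that independence holds at all $\alpha<\delta$. Write $A_\alpha=\Phi(I_\alpha)$. We enlarge $W$ as needed, using free steps so that it remains standard at limits.

\emph{Step 1: common coordinates.} We construct a continuous chain $B^+_\alpha=\Phi(I_\alpha+P_\alpha)\supseteq B_\alpha$, with $P_0\neq\emptyset$ and $|B_\alpha^+|=|B_\alpha|$, such that $B^+_\alpha$ is independent from the original $W$ over $B_\alpha$. The first term exists by Thm. \ref{ap} and existence. At limits we use the induction hypothesis.

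At a successor, $B^+_\alpha\ind_{B_{\alpha+1}}W$. So $B^+_\alpha\cup B_{\alpha+1}$ lies in a standard $V$ of size $|B_{\alpha+1}|$ with $V\ind_{B_{\alpha+1}}W$. By transitivity $A_{\alpha+1}\ind_{A_\alpha}B^+_\alpha$. By uniqueness, $V$ embeds in some $\Phi(I_{\alpha+1}+P_{\alpha+1})$ over $A_{\alpha+1}\cup B^+_\alpha$. Place this object independently from $W$ over $V$.

Similarly, replace $C$ by a free extension which is independent over $C$ from everything constructed so far. By transitivity we may now assume that $B_\alpha=\Phi(I_\alpha+P_\alpha)$ and $C=\Phi(I_\delta+Q)$ with $Q\neq\emptyset$.

\emph{Step 2: a common size.} Choose $\rho>|W|+\delta$ and $S\subseteq\rho^+$ as above, and a set $F_0$ of cardinality $\rho$. For $Y$ one of $A_\alpha,B_\alpha,C$, write $Y[F]$ for $Y$ with the coordinates $F$ added. We construct a decreasing continuous sequence $F_\alpha$, losing at most $|W|$ points at each step. At the same time we place $C[F_0]$ and the $B_\alpha[F_\alpha]$ compatibly in extensions of $W$ of size $\rho$, so that
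\[C[F_\alpha]\ind_{A_\alpha[F_\alpha]}B_\alpha[F_\alpha].\]
To start, embed $W$ in $\Phi(I_\delta+Q+P_0+R)$ over $C\cup B_0$, and add $F_0$. Limits below $\delta$ are covered by the induction hypothesis.

At a successor, embed everything in $\Phi(I_\delta+Q+P_\alpha+F_\alpha+R)$ over $C[F_\alpha]\cup B_\alpha[F_\alpha]$. Move the points of $F_\alpha$ in a support of $W$ into $R$, and call the rest $F_{\alpha+1}$. We have $C\ind_{A_{\alpha+1}}B_{\alpha+1}$. So, after enlarging $R$, there is an isomorphism
\[\Phi(I_\delta+Q+P_{\alpha+1}+R')\cong\Phi(I_\delta+Q+P_\alpha+R)\]
over $C\cup B_\alpha$ which restricts to the given embedding of $B_{\alpha+1}$. Add $F_{\alpha+1}$ by Cor. \ref{adding}(2). The restriction of the result places $B_{\alpha+1}[F_{\alpha+1}]$.

Choose distinct $x_\beta\in F_\delta$ for $\beta<\delta$, and let $G_\alpha=F_\delta\setminus\{x_\beta:\beta\geq\alpha\}$. Put $A^*_\alpha=A_\alpha[G_\alpha]$, $B^*_\alpha=B_\alpha[G_\alpha]$ and $C^*=C[F_\delta]$. Transitivity gives $C^*\ind_{A^*_\alpha}B^*_\alpha$ for $\alpha<\delta$. Since $C\ind_{A_\delta}A^*_\delta$, it remains to prove that $C^*\ind_{A^*_\delta}B^*_\delta$.

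\emph{Step 3: repeating the configuration.} Call a square \emph{free} if it is isomorphic to the image under $\Phi$ of a strict square of sets of cardinality $\rho$. Regard it as a morphism between arrows. By Thm. \ref{cubes}, any two continuous chains of free squares of the same length below $\rho^+$ are isomorphic, and their composites are free. Let $W^*$ be a free extension of size $\rho$ of the ambient object of Step 2. By uniqueness and Thm. \ref{ap}, the square $(A^*_\alpha\to B^*_\alpha)\to(C^*\to W^*)$ is free for each $\alpha<\delta$.

We build a continuous chain of arrows $(M_\xi\to N_\xi)_{\xi<\rho^+}$ such that the square from $\zeta$ to $\xi$ is free whenever $\zeta<\xi$ and $\zeta\notin S$. At $\xi\notin S$ take a free step. At limits the requirement follows by passing to a closed cofinal set disjoint from $S$. At $\xi\in S$, the chain restricted to such a set of order type $\delta$ is isomorphic to $(A^*_\alpha\to B^*_\alpha)_{\alpha<\delta}$. This identifies stage $\xi$ with $A^*_\delta\to B^*_\delta$, and we let stage $\xi+1$ be $C^*\to W^*$. The requirement is preserved by the previous paragraph.

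Both chains $M_\xi$ and $N_\xi$ have free steps. As $S$ is stationary, local character gives $\xi\in S$ with $M_{\xi+1}\ind_{M_\xi}N_\xi$. This is the desired independence.
\end{proof}

\begin{cor}[Independence is local]\label{local}
Let $A\subseteq B,C$ be standard objects of the same size. If $b\ind_Ac$ for all subobjects $b\subseteq B$ and $c\subseteq C$ of size $\chi$, then $B\ind_AC$.
\end{cor}
\begin{proof}
Induct on the size, the case $\chi$ being trivial. By closing under supports, exhaust the three objects by coordinate chains $A_\alpha\subseteq B_\alpha,C_\alpha$ of a common smaller size, with $B_\alpha\ind_{A_\alpha}A$ and $B_\alpha\ind_{C_\alpha}C$. By transitivity the hypothesis passes to each stage. So $B_\alpha\ind_{A_\alpha}C_\alpha$, and hence $B_\alpha\ind_{A_\alpha}C$. Now apply Thm. \ref{continuity}.
\end{proof}

\subsection{Arbitrary large objects}
Call an object \emph{large} if its size is at least the next closed cardinal $\chi_1>\chi$. In a large object, any fewer than $\chi_1$ elements lie in a subobject of size $\chi_1$, which is standard by Thm. \ref{purity}(3). We compute independence there. Inside a large object, any subobject of size $\chi$ has a free extension of size $\chi$ containing $\chi$ prescribed elements.

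\begin{defn}[Generic extensions and cores]
Let $O\subseteq X$ have size $\chi$, and let $N\supseteq O$ be large or standard. We say that $X$ is \emph{generic over} $N$, with base $O$, if $X\ind_OY$ for all subobjects $Y\subseteq N$ of size $\chi$. A \emph{core} of a pair $A\subseteq B$ is a pair $A_0\subseteq B_0$ of size $\chi$, with $A_0\subseteq A$ and $B_0\subseteq B$, such that $B_0$ is generic over $A$ with base $A_0$.
\end{defn}

By Rem. \ref{smallbase}, a generic $X$ is independent over $O$ from every standard subobject of $N$ containing $O$. So its type over such a subobject is determined.

\begin{lem}\label{cores}\
\begin{enumerate}
\item In a large pair, every subpair of size $\chi$ lies in a core which is free over it in both components and contains $\chi$ prescribed elements.
\item If $X$ is generic over each member of a directed family of large objects, then it is generic over their colimit.
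\end{enumerate}
\end{lem}
\begin{proof}
If (1) failed, we could build a chain of length $\chi^+$ contradicting local character. For (2) it suffices to treat chains of regular length $\delta$, and the case $\delta>\chi$ is trivial. Otherwise a subobject of size $\chi$ of the colimit lies in the colimit of a continuous chain, with free steps, of subobjects of size $\chi$ of the given terms. Apply Thm. \ref{continuity} with the constant base $O$.
\end{proof}

\section{Prime cubes}\label{primes}

Fix $O\subseteq X$ of size $\chi$. All copies of $X$ are taken over $O$. Copies $X_i$ are \emph{independent over} $A\supseteq O$ if each is independent over $O$ from the union of $A$ and finitely many of the others. This determines the type over $A$ of every finite subfamily. It suffices to check each $X_i$ against its predecessors in some ordering, since by uniqueness any finitely many of them can then be placed on disjoint sets of coordinates.

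\subsection{Atomic systems}
Work at a closed scale $\lambda>\chi_1$.

\begin{defn}[Prime cubes]
A small set $d\subseteq D$ \emph{isolates} a small tuple $a$ over $D$ if every tuple with the type of $a$ over $d$ has the type of $a$ over all small subsets of $D$. An object is \emph{atomic} over $D$ if all its small tuples are isolated over $D$.

A \emph{marked} $n$-cube is a cube $(A_s)$ with an arrow $O\to A_\emptyset$ and a copy $X_i\subseteq A_{\{i\}}$ of $X$ for each $i$. Put
\[\partial_s=\bigcup_{t\subsetneq s}A_t\cup\bigcup_{i\in s}X_i.\]
A marked cube of objects of size $\lambda$ is \emph{prime} if the $X_i$ are independent over $A_\emptyset$ and each $A_s$ with $s\neq\emptyset$ is atomic over $\partial_s$.
\end{defn}

\begin{rem}[Back and forth]\label{bf}
An object of size $\lambda$ is the colimit of an $\omega$-chain of small subobjects. So if $A_s$ is atomic over $\partial_s$, any elementary map from $\partial_s$ into an object of size at least $\lambda$ extends to an arrow on $A_s$. If the target has size $\lambda$ and is atomic over the image, the map extends to an isomorphism. The same holds when the elementary map is also prescribed on a small tuple.
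\end{rem}

A finite family of small sets $Y_t\subseteq A_t$, increasing with $t$ and containing $O$ and the relevant marks, is \emph{complete} if $Y_t\cap\partial_t$ lies in the earlier $Y$'s and the marks, and isolates $Y_t$ over $\partial_t$. Any small family extends to a complete one, by working downwards.

\begin{lem}[Gluing]\label{glue}
Let $(A_s)$ be a system of subobjects of size $\lambda$, indexed by a downward closed family of finite sets. Suppose that the marks $X_i$ are independent over $A_\emptyset$, and that each $A_s$ with $s\neq\emptyset$ is atomic over $\partial_s$.
\begin{enumerate}
\item A set which isolates $a\subseteq A_s$ over $\partial_s$ also isolates it over the union of $\partial_s$ with finitely many marks and finitely many $A_t$, $t\not\supseteq s$.
\item Compatible arrows defined on the $A_s$ and the marks are jointly elementary on finite unions, provided the images of the marks are independent over the image of $A_\emptyset$.
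\item If $i\notin t$, then $X_i$ is generic over $A_t$, and $A_{t\cup\{i\}}$ (if present) is atomic over $A_t\cup X_i$.
\end{enumerate}
\end{lem}
\begin{proof}
We prove (1) by induction on the number of vertices involved, with $s$ maximal among them. Let $d$ isolate $a$, and let $y$ be a small tuple in the larger union. It suffices to find $y'\subseteq\partial_s$ with $y'\equiv_dy$.

Put $dy$ in a complete family $(Y_t)_{t\neq s}$, together with the marks. For $j\notin s$ choose copies $X'_j\subseteq A_\emptyset$ which are independent over $Y_\emptyset$. The map $g$ which fixes $Y_\emptyset$ and the $X_i$ for $i\in s$, and sends $X_j$ to $X'_j$, is elementary. Extend $g$ to the $Y_t$ in increasing order of $t$. If $t\subseteq s$, use the identity. Otherwise realize the image of the isolating type of $Y_t$ inside $A_{t\cap s}$. By the induction hypothesis $g$ remains elementary. Take $y'=g(y)$.

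Item (2) follows from (1) by adding one vertex at a time. For the first half of (3), apply (2) to the identity of $A_t$ and a generic copy of $X$. For the second half, apply (1) successively to the members of a complete family.
\end{proof}

\begin{cor}\label{auto}
Let $(Y_t)$ be a complete family in a prime cube. Every automorphism of $A_s$ over $\partial_s\cup Y_s$ extends to an automorphism of the marked cube over all the $Y_t$.
\end{cor}
\begin{proof}
Take the identity on $A_t$ for $t\not\supseteq s$. Extend to the other vertices in increasing order, using Lem. \ref{glue}(2) and Rem. \ref{bf}. At each step $Y_t$ can be kept fixed, since its isolating set is fixed.
\end{proof}

\subsection{Raising the dimension}

\begin{thm}[Existence of prime cubes]\label{primethm}
For every $n$ there are $k<\omega$ and a good full subcategory $\ck_n$ of the marked $n$-cubes, closed under directed colimits, whose objects of size $\lambda$ are prime for all sufficiently large $\lambda\in C_k$.
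\end{thm}

For $\ck_0$ take the large objects under $O$. This category is good by Thms. \ref{purity} and \ref{ap}. We now suppose that $\ck_n$ and $k$ are given, and construct $\ck_{n+1}$.

\begin{con}[Dominated arrows]
Since $\ck_n$ is good, Secs. \ref{promenade} and \ref{independence} apply to it, with a closed cardinal $\kappa>\chi_1$ in place of $\chi$. Here and in the next proposition, the words standard, free, large and core, and the symbol $\ind$, refer to $\ck_n$. A copy of $X$ in the bottom of an object is \emph{generic over} a subobject $N$ if it is generic over the bottom of $N$. By pushing, if $X$ lies in $V\supseteq N$ and is generic over $N$, and $N'\ind_NV$, then $X$ is generic over $N'$.

Consider pairs $A\subseteq B$ in $\ck_n$ with a copy of $X$ in $B$ which is generic over $A$. If $A,B$ are standard of the same size, the pair is \emph{dominated} when $N\ind_AB$ for every standard $N\supseteq A$, in any standard extension of $B$, over which $X$ is generic. Let $\ck_{n+1}$ consist of the large pairs all of whose cores containing $X$ are dominated. We regard them as marked $(n+1)$-cubes with $X_{n+1}=X$.
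\end{con}

\begin{prop}\label{dominated}
The category $\ck_{n+1}$ is good and closed under directed colimits. Let $(A,B)\in\ck_{n+1}$ have sufficiently large size $\lambda\in C_k$. Then $|A|=|B|=\lambda$. Moreover, for every small $b\subseteq B$ there is a small $a\subseteq A$ such that every automorphism of $B$ over $a\cup X$ agrees on $b$ with an automorphism over $A\cup X$.
\end{prop}
\begin{proof}
\emph{Step 1: heredity.} Let $(A_0,B_0)\subseteq(A_1,B_1)$ be standard pairs with $X\subseteq B_0$ and $B_0\ind_{A_0}A_1$. We claim that if the second is dominated, so is the first. Let $X$ be generic over $N\supseteq A_0$. We may assume that $B_0\cup N$ lies in a standard $V$ with $V\ind_{B_0}B_1$. Then $A_1\ind_{A_0}V$, so $A_1\cup N$ lies in a standard $N'$ with $N'\ind_NV$. Now $X$ is generic over $N'$, whence $N'\ind_{A_1}B_1$ and $N\ind_{A_0}B_0$.

Consequently, a large pair with $X$ generic over $A$ belongs to $\ck_{n+1}$ as soon as any $\kappa$ of its elements lie in a dominated subpair.

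\emph{Step 2: existence.} For $\nu\geq\kappa$, start with a standard pair of size $\nu$ with $X$ generic. Such a pair exists, since the bottom of a sufficiently large free extension of $A$ contains a generic copy of $X$. If no pair of size $\nu$ were dominated, Rem. \ref{smallbase} and Lem. \ref{cores}(2) would let us continue for $\nu^+$ free steps, keeping $X$ generic, with $A_{\xi+1}\nind_{A_\xi}B_\xi$. This contradicts local character.

\emph{Step 3: colimits.} Consider a chain in $\ck_{n+1}$ of regular length $\delta$. Genericity passes to its colimit by Lem. \ref{cores}(2). If $\delta>\kappa$, Step 1 applies directly. Otherwise, by Lem. \ref{cores}(1), any $\kappa$ elements of the colimit lie in the colimit of a continuous chain of pairs with free steps, whose non-limit terms are cores of the given objects. That colimit is dominated by Thm. \ref{continuity}, and Step 1 applies again. This gives closure under directed colimits.

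For large $\nu=\nu^\kappa$, closing under the choice of cores puts any $\nu$ elements in a subpair of size at most $\nu$ which belongs to $\ck_{n+1}$. So $\ck_{n+1}$ is accessible.

\emph{Step 4: sizes.} If the pair has size $\lambda$, then $|B|=\lambda\geq|A|$. Suppose $|A|<\lambda$, and put $A\cup X$ in a small standard $V\subseteq B$. Choose $A_0\subseteq A$ of size $\kappa$ and an element $y\in B\setminus V$ with $y\ind_{A_0}V$. Take a core $(A_1,B_1)$ with $A_0\subseteq A_1$ which contains $X$ and $y$. Then $A_1\cup\{y\}$ lies in a standard $N$ with $N\ind_{A_1}V$. Domination gives $N\ind_{A_1}B_1$, so $y\in A_1$, a contradiction.

\emph{Step 5: isolation.} Now $A$ and $B$ are standard. Put $b\cup X$ in a standard subpair $(A_0,B_0)$ with $|A_0|=|B_0|<\lambda$ and $B_0\ind_{A_0}A$. Its cores are cores of $(A,B)$. Thus if $X$ is generic over $N\supseteq A_0$, every subobject of $B_0$ of size $\kappa$ is independent from $N$ over $A_0$. By Cor. \ref{local} and Rem. \ref{smallbase}, the pair $(A_0,B_0)$ is dominated. By uniqueness, $A_0\cup X$ therefore isolates $B_0$ over $A\cup X$, for types in $\ck_n$. (Here the type of a tuple together with $X$ means its orbit under isomorphisms.) So $B$ is atomic over $A\cup X$ in $\ck_n$, and back and forth gives the assertion about automorphisms.

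\emph{Step 6: categoricity.} Given two pairs of size $\lambda$, identify their first components, and call them $(A,B,X)$ and $(A,B',X')$. Let $Y$ be a complete family in the prime cube $A$. By Thm. \ref{purity}(3) for $\ck_n$, the cubes $A,B,B'$ are isomorphic over $Y$. In particular $Y$ is complete in each of them. The copies $X$ and $X'$ have the same type over $Y_\emptyset$ in $\ca$. By Cor. \ref{auto}, some isomorphism $B\cong B'$ over $Y$ sends $X$ to $X'$. As $Y$ was arbitrary, Step 5 and back and forth give such an isomorphism over $A$.
\end{proof}

\begin{proof}[Proof of Thm. \ref{primethm}]
Let $(A,B)\in\ck_{n+1}$ have sufficiently large size in $C_k$. Its marks are independent over $A_\emptyset$, and both $A$ and $B$ are prime $n$-cubes. We must show that each vertex $T=B_s$ is atomic over its boundary
\[D=A_s\cup X\cup\partial_s,\]
where $\partial_s$ is computed in $B$. We treat the $s$ in increasing order, increasing $k$ by one each time. So assume that the earlier vertices are atomic at all sufficiently large scales in $C_k$, and let the size be $\lambda'\in C_{k+1}$. The set $D$ is tame, by Lem. \ref{tame} applied to a faithful blueprint of $\ck_{n+1}$. The same holds at smaller closed scales.

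\emph{Claim. Every type $q$ of a small tuple over a small $d\subseteq D$ has a realization in $T$ which is isolated over $D$.}

Suppose not. Let $\sigma$ be the length of the tuple and let $\theta\geq\sigma$ be given by tameness. Choose a strong limit $\rho<\lambda'$ of cofinality greater than $\theta$, and a sufficiently large $\lambda\in C_k$ with $\rho+|d|<\lambda<\lambda'$.

We build a continuous chain, indexed by $i\leq\rho$, of subobjects of $(A,B)$ of size $\lambda$. Write $D_i\subseteq T_i$ for their counterparts of $D\subseteq T$. For $\eta\in2^i$ we also build an object $W_\eta\in\ca$ of size $\lambda$ and a map $h_\eta:D_i\to W_\eta$ which is elementary at scale $\lambda$. Both increase along branches. Start with $d\subseteq D_0$, with $W_\emptyset=T_0$, with $h_\emptyset$ the inclusion, and with a realization $c^*\subseteq T_0$ of $q$.

At limits take colimits, vertex by vertex. By Lems. \ref{glue}(3) and \ref{cores}(2), the image of each mark is generic over the image of the largest boundary vertex omitting it. So the images of the marks are independent over the image of the bottom, and $h_\eta$ is elementary by Lem. \ref{glue}(2).

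At a successor, Lem. \ref{extension} and Thm. \ref{ap} give $c^0_\eta\subseteq T$ such that $h_\eta$ remains elementary when extended by $c^0_\eta\mapsto c^*$. This tuple realizes $q$, so $D_i$ does not isolate it. Hence there is $c^1_\eta\equiv_{D_i}c^0_\eta$ with a different type over some $\theta$-tuple $e_\eta\subseteq D$. Put all these tuples in stage $i+1$. For $\epsilon=0,1$, use Lem. \ref{extension} to extend $h_\eta$ and $c^\epsilon_\eta\mapsto c^*$ to an arrow $T_{i+1}\to W_{\eta\epsilon}$. Let $h_{\eta\epsilon}$ be its restriction.

Finally, pull back the type of $c^*$ along the $h_\eta$ for $\eta\in2^\rho$. This gives $2^\rho$ types of $\sigma$-tuples over the union of the $e_\eta$, a set of cardinality at most $\rho=\rho^\sigma$. This contradicts Thm. \ref{purity}(4) and proves the claim.

Now let $b\subseteq T$ be small. Take a complete family $Y$ in $A$ containing the set $a$ of Prop. \ref{dominated}. As in Step 6, it is complete in $B$. Let $d$ isolate $bY_s$ over $\partial_s$, taking $d=\emptyset$ if $s=\emptyset$. By the claim, some $b'$ with the type of $b$ over $d\cup Y_s\cup X$ is isolated over $D$.

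By back and forth, an automorphism of $T$ over $\partial_s\cup Y_s\cup X$ sends $b$ to $b'$. It extends to $B$ over $Y$ by Cor. \ref{auto}. So some automorphism of $B$ over $A\cup X$ sends $b$ to $b'$. This automorphism preserves $D$, and hence $b$ is isolated over $D$ too.
\end{proof}

\section{Categoricity}\label{categoricity}

Up to isomorphism there is only a set of pairs $O\subseteq X$ of size $\chi$. By Thm. \ref{primethm} we can therefore fix $\lambda\in\bigcap_kC_k$ at which there are prime $n$-cubes for all these pairs and all $n$.

\begin{prop}[Any two proper extensions can interact]\label{interact}
Let $A\subsetneq B$ and $A\subseteq W$ be standard of size $\nu\geq\lambda$. Let $(O',Y)$ be a core of $(A,W)$ with $Y\neq O'$. Then $B$ and $W$ have a standard amalgam over $A$, of size $\nu$, in which $Y\nind_AB$.
\end{prop}
\begin{proof}
Choose a core $(O,X)$ of $(A,B)$ with $O'\subseteq O\neq X$, and suppose that the conclusion fails. We first observe:
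\begin{quote}
$(\dagger)$ If $A'\supseteq O$ has size $\lambda$, any copies of $X$ and $Y$ which are generic over $A'$ are independent over $A'$.
\end{quote}
Indeed, embed $A'$ in $A$ over $O$, and place $A$ independently from the two copies over $A'$. By uniqueness they are copies of $X$ and $Y$ over $A$, and they extend to copies of $B$ and $W$. So they are independent over $A$, and by transitivity over $A'$.

Let $\Theta>\lambda$ be closed. In a sufficiently large standard object take $A_\emptyset\supseteq O$ of size $\lambda$ and copies $(X_i)_{i<\Theta}$ of $X$ independent over it. We choose subobjects $A_s$, for finite $s\subseteq\Theta$, so that each cube $(A_t)_{t\subseteq s}$ is prime. Given the $A_t$ for $t\subsetneq s$, Lem. \ref{glue}(2) and Rem. \ref{bf} identify them, vertex by vertex, with the boundary of a prime $|s|$-cube. The same results extend this identification to an embedding of its top, whose image is $A_s$.

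The colimit $N$ of the $A_s$ has size at least $\Theta$, since $X\neq O$. So it contains a copy of $Y$ which is generic over $A_\emptyset$. We claim that this copy is generic over every $A_s$.

Let $s=t\cup\{i\}$ with $i\notin t$, assume the claim for $t$, and let $a\subseteq A_s$ have size $\chi$. By Lem. \ref{glue}(3), some small $d\cup X_i$ with $d\subseteq A_t$ isolates $a$ over $A_t\cup X_i$. We may take $d\supseteq O$ standard with $a\ind_dA_t$. By $(\dagger)$ and pushing, there is $Y'\subseteq A_t$ with $Y'\equiv_{dX_i}Y$. Choose $a'$ with $a'Y'\equiv_{dX_i}aY$. Isolation gives $a'Y'\equiv aY'$. Since $Y'\ind_{O'}d$ and $Y'\ind_da$, we have $Y'\ind_{O'}a$. Thus $Y\ind_{O'}a$, proving the claim.

By Lem. \ref{cores}(2), $Y$ is generic over $N$. But $Y\subseteq N$, so $Y=O'$, a contradiction.
\end{proof}

\begin{thm}[Eventual categoricity]\label{main}
Assume $\square_\rho$ for arbitrarily large $\rho$. If $\ca$ is categorical in arbitrarily large sizes, then it is categorical in all sufficiently large sizes.
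\end{thm}
\begin{proof}
We show by induction on $|M|$ that every object $M$ of size at least $\lambda$ is standard. This holds at $\lambda$ by Thm. \ref{purity}(3). Let $\lambda\leq\nu<|M|$. An object of size at most $\nu$ which contains one of size $\nu$ is standard by induction, and has size $\nu$ by Thm. \ref{ap}. So the constructions below may be continued by colimits.

\emph{Step 1: absorbing a small piece.} Let $A\subseteq M$ and $A\subseteq W$ with $|A|=|W|=\nu$, and let $y$ be an element of $W$. We find $A\subseteq A'\subseteq M$ and an amalgam of $A'$ and $W$ over $A$, both of size $\nu$, in which $y\in A'$.

Starting from $(A,W)$, build a continuous chain of pairs $M_\xi\subseteq W_\xi$ of size $\nu$, with $M_\xi\subseteq M$. Inside it build a continuous chain of subpairs $O_\xi\subseteq Y_\xi$ of size $\chi$, with free steps and $y\in Y_0$. Stop if $Y_\xi\subseteq M_\xi$. Otherwise we can arrange that $Y_\xi\nind_{O_\xi}M_{\xi+1}$. If $(O_\xi,Y_\xi)$ is not a core of $(M_\xi,W_\xi)$, this already holds with $M_{\xi+1}=M_\xi$. If it is a core, apply Prop. \ref{interact} to any proper extension $M_{\xi+1}\subseteq M$ of $M_\xi$ of size $\nu$. In either case Rem. \ref{smallbase} lets us choose the next subpair with $Y_\xi\nind_{O_\xi}O_{\xi+1}$. By local character the construction stops before $\chi^+$.

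\emph{Step 2: absorbing an extension.} Apply Step 1 successively to $\nu$ elements which generate $W$, each time continuing with the pair just obtained. This embeds $W$ in $M$ over $A$. In particular, every subobject of $M$ of size $\nu$ has a free extension of size $\nu$ inside $M$.

\emph{Step 3: conclusion.} Enumerate $|M|$ elements which generate $M$. Build a continuous chain of subobjects $A_\xi$ of size $\lambda+|\xi|$, for $\xi<|M|$. At each step first include the $\xi$-th generator and then pass to a free extension. By Thm. \ref{ap} the steps are free. So $M$ is the colimit of a coordinate chain, and is standard.
\end{proof}

\begin{cor}[The uniform version]\label{uniform}
Assume $\square_\rho$ for arbitrarily large $\rho$, as is the case if $0^\sharp$ does not exist. For every $\mu$ there is $H(\mu)$ with the following property. Suppose that $\ca$ is $\mu_0$-accessible for some $\mu_0\leq\mu$, with at most $\mu$ arrows in a skeleton of its $\mu_0$-presentable objects. If $\ca$ is categorical in one size $\geq H(\mu)$, then it is categorical in all such sizes.
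\end{cor}
\begin{proof}
There is only a set of such categories up to equivalence. For each of them, either the categoricity sizes or the other sizes are bounded. Take $H(\mu)$ above all these bounds. If $0^\sharp$ does not exist, Jensen's covering lemma gives $\square_\rho$ for every singular $\rho$ \cite{Dev}.
\end{proof}

\section{Toolbox}\label{toolbox}

This section proves the results left unproved in Sec. \ref{promenade}. We work in ZFC.

\subsection{Purity}\label{tpurity}
We do not yet know that sizes are monotone along arrows, so we need a way to bound them from below.

\begin{lem}\label{size}
Let $\lambda\geq2^\mu$, let $\gamma$ be an ordinal, and let $M\subseteq E(\gamma)$ have more than $2^\lambda$ elements. Then $M$ has $\lambda$ elements which are not all contained in a subobject of $E(\gamma)$ of size less than $\lambda$.
\end{lem}
\begin{proof}
Enumerate supports increasingly. By Erd\H{o}s--Rado there are distinct elements $(x_\alpha)_{\alpha<\lambda}$ with a common pattern, such that each entry of their supports is constant or increasing in $\alpha$. Suppose that they lie in $E(J)$ with $\mu\leq|J|<\lambda$. Along $\alpha<|J|^+$, the positions of these entries relative to $J$ stabilize. So two of the $x_\alpha$ have the same pattern over $J$. As they lie in $E(J)$ they are equal, a contradiction.
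\end{proof}

\begin{proof}[Proof of Thm. \ref{purity}]
Fix $\theta$. Below, $\lambda$ and $\lambda'$ range over sufficiently large categoricity sizes. Call a $\theta$-tuple in an object of size $\lambda$ \emph{maximal} if no arrow to an object of size $\lambda$ increases its $\ext_\theta$. Such arrows preserve maximality.

\emph{Step 1: records.} For a set $J$ of ordinals, order $J\times(\omega^*+\theta^+)$ lexicographically. Let $I(J)$ be the set of finite words in this alphabet, ordered lexicographically with each word before its extensions. Between any two points of $I(J)$ there is a copy of $I(J)$.

If $|J|=|J'|=\lambda$, then $I(J)$ embeds in $I(J')$. Indeed, by induction every ordinal below $\lambda^+$ embeds in $I(J')$ with no image a prefix of another. Appending a letter gives such an embedding of the alphabet, and we then concatenate.

The \emph{record} of a $\theta$-tuple in $E(I(J))$ consists of its pattern and, for each cut of its support, whether $I(J)$ has zero, one or more points in that cut. For $|J|=|J'|=\lambda$, two tuples with the same record are sent to each other by arrows. So maximality depends only on the record. There is only a set of records, so we can fix $\lambda$ whose set $\mathcal R$ of maximal records is shared by arbitrarily large $\lambda'$.

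If $J\subseteq\lambda'$ is closed under suprema below $\lambda'$ and contains $0$, then records in $I(J)$ and $I(\lambda')$ agree. For let a word begin with $w(\alpha,q)$, where $w\in I(J)$ and $\alpha\notin J$. Its cut over a support of cardinality $\theta$ also contains $w(\max(J\cap\alpha),q')$ for all large $q'$.

\emph{Step 2: making tuples maximal.} Let $\Psi$ be a faithful blueprint and $M\subseteq\Psi(\emptyset)$. Run through all $\theta$-tuples $a\subseteq M$ and all pairs $(B,b)$ with $|B|\leq\theta$. If for every $\Theta$ some extension of $\Psi(\Theta)$ realizes $(B,b)$ at $a$, enlarge $\Psi$ by Lem. \ref{extract} so that $\Psi(\emptyset)$ does. At the end, all $\theta$-tuples of $M$ are maximal in $\Psi(\lambda')$ for all large $\lambda'$.

Choose such a $\lambda'$ sharing $\mathcal R$, and identify $\Psi(\lambda')$ with $E(I(\lambda'))$. Then all $\theta$-tuples of $M$ have their records there in $\mathcal R$. Repeat with $\Psi(\lambda')$ in place of $M$ and $\Psi(\lambda'+-)$ in place of $\Psi$, taking colimits at limit stages. We obtain a chain $M_i=E(I(\lambda_i))$, for $i<\theta^+$, with $\lambda_0>2^\lambda$, in which the $\theta$-tuples of $M_i$ have records in $\mathcal R$ in $M_{i+1}$. The chain lies in the value at $\emptyset$ of a faithful blueprint, and hence in some $E(\gamma)$.

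\emph{Step 3: purity in size $\lambda$.} Choose $\lambda$ elements of $M_0$ by Lem. \ref{size}. Take an increasing chain of subobjects $E(I(J_i))\subseteq M_i$ containing them, where the $J_i$ have cardinality $\lambda$ and are closed as in Step 1. Its colimit has size exactly $\lambda$. Each of its $\theta$-tuples appears at some stage and is maximal at the next. By categoricity, all arrows between objects of size $\lambda$ are $\theta$-pure.

\emph{Step 4: purity in all large sizes.} Apply Rem. \ref{EMf} to coslice categories and use Replacement. This gives a bound such that, in any object larger than the bound, every subobject of size at most $(2^\lambda)^+$ maps to some $E(\gamma)$.

Let $M\to N$ have sufficiently large domain, let $a\subseteq M$ be a $\theta$-tuple, and let $a\subseteq B\subseteq N$ with $|B|\leq\theta$. Take a subobject $N_1\subseteq N$ of size at most $(2^\lambda)^+$ which contains $B$ and a subobject of $M$ that includes $a$ and has more than $2^\lambda$ elements. By Lem. \ref{size} there are $M_0\subseteq M$ and $N_0\subseteq N_1$ of size exactly $\lambda$ with $a\subseteq M_0\subseteq N_0$ and $B\subseteq N_0$. Step 3 maps $B$ into $M_0$ over $a$. This gives $h(\theta)$.

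\emph{Step 5: types.} For $M=N$, Step 4 can be performed with witnesses for all members of $\ext_\theta(a,M)$ included in $M_0$. As $M_0\cong E(\lambda)$, the tuple $a$ has the same $\ext_\theta$ as a tuple in $E(\lambda)$, and hence, by Step 3, as a tuple in an arbitrarily large $E(I)$. There $\ext_\theta$ depends only on the pattern, since linear orders amalgamate.

For fixed $\sigma$ we thus get equivalence relations on the set of patterns of $\sigma$-tuples. They become finer as $\theta$ grows, so they stabilize at some $\theta(\sigma)$. Define the type of a $\sigma$-tuple to be its $\ext_{\theta(\sigma)}$. Equal types give equal $\ext_\theta$ for all $\theta<\chi$, and (1) follows.

For (2), put $ab$ in a small subobject $B$ of size at least $h(\theta(|ab|))$, and map $B$ to the other side with $a\mapsto a'$. By purity this can be done inside any sufficiently large subobject containing $a'$. Item (3) follows by back and forth along $\omega$-chains of small subobjects. For (4), move the parameters into $E(\chi)$ and count patterns over their support, which is well-ordered.
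\end{proof}

\subsection{Tame sets}\label{ttame}

\begin{proof}[Proof of Lem. \ref{tame}]
Let $J'\subseteq J$ be small and let $S\subseteq J$ support two $\sigma$-tuples. Record their pattern and the set $S\cap J'$. For each cut of $S$, record whether $J'$ has no point there, exactly one (with its label), or more. For each record compatible with some labelled order $J''$ for which the two tuples have different types over $D(J'')$, take the least cardinality of such a $J''$. By Replacement some $\theta=\theta^\mu<\chi$ bounds these cardinalities.

If $J'$ is $\theta$-dense, the corresponding $J''$ embeds in $J'$ over $S$. So tuples which differ over $D(J')$ differ over a $\theta$-tuple of $D(J')$. Every small subset of $J$ lies in a small $\theta$-dense $J'$.
\end{proof}

\begin{rem}\label{anytype}
This argument applies to any notion of type which is determined by the pattern and is uniformly definable from parameters in $V_\chi$.
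\end{rem}

\begin{proof}[Proof of Lem. \ref{extension}]
Suppose that $f$ remains elementary when extended by $a\mapsto a'$, with $a$ small, and let $b$ be small. Put $\sigma=|ab|+\mu$ and let $\theta\geq\sigma$ be given by tameness. We take supports of elements of $fD$ in $I'\setminus K'$.

Closing off in $\sigma^+$ steps gives small sets $D_1\subseteq D$ and $I_1\subseteq I'$ with the following properties. The set $I_1$ meets $K'$ and supports $a'$ and $fD_1$. For every $S\subseteq I_1$ of cardinality at most $\sigma$ and every $\theta$-tuple $c\subseteq D$, there is $c_1\subseteq D_1$ such that $\tp(abc_1)=\tp(abc)$ and $fc_1$ has the pattern of $fc$ over $S$.

Choose $b'\subseteq E(I_1\cup K')$ with $\tp(a'b',fD_1)=\tp(ab,D_1)$. Let $S$ consist of a point of $I_1\cap K'$ and the part of a support of $a'b'$ outside $K'$. As $K'$ is convex, $fc$ and $fc_1$ have the same pattern over $S\cup K'$. Therefore
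\[\tp(a'b',fc)=\tp(a'b',fc_1)=\tp(abc_1)=\tp(abc).\]
By tameness, $f$ remains elementary when extended by $ab\mapsto a'b'$.

The situation is symmetric, so we can go back and forth $\omega$ times. Include in the stages the small part of $D$ and an $\omega$-chain of small subobjects generating each of its other parts. The resulting isomorphism then extends $f$.
\end{proof}

\subsection{Cubes of words}
We first construct a class of cubes of size $\chi$ which is closed under faces and permutations of the directions. We then show that its members are homogeneous.

\begin{defn}[Alphabets]
An $n$-\emph{alphabet} is a linear order $J$ of \emph{letters}, labelled by subsets of $n$, which is the union of a given $\omega$-chain of small sets $J^k$. A set is \emph{bounded} if it lies in some $J^k$. We require $J\neq\emptyset$ and the following.
\begin{enumerate}
\item[(A1)] Let $S$ be bounded and let $R$ be a small labelled order. Some bounded set contains, for each $x\in S$, a copy of $R$ immediately to the left of $x$, in the sense that no letter of $S$ intervenes.
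\item[(A2)] For bounded $S$ and $\theta<\chi$, there is a bounded $J_1\supseteq S$ such that every bounded $S'$ of cardinality at most $\theta$ embeds in $J_1$ over $S'\cap J_1$, preserving labels.
\end{enumerate}
An alphabet is \emph{special} if each $J^{k+1}$ is $|J^k|^+$-saturated as a labelled order. It is $\tau$-\emph{wide} if copies of $R$ also exist immediately to the right of the letters of $S$, for all $S$ and $R$ of cardinality at most $\tau$, bounded or not.
\end{defn}

\begin{rem}[Examples]\label{wide}
Special alphabets exist. By back and forth, an isomorphism between bounded subsets of two special alphabets extends to the alphabets.

To get a $\tau$-wide alphabet for $\tau<\chi$, take a special alphabet $Z$ and a small $\tau^+$-saturated labelled order $Q$. Use as letters the nonempty finite sequences from the ordered sum $Z+Q$, labelled by their last entries and filtered by the $Z^k$. Order them lexicographically, placing each sequence after its continuations by $Z$ and before its continuations by $Q$. In this alphabet every small set has a bounded copy over any of its bounded subsets.
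\end{rem}

\begin{con}[The cube of an alphabet]
Order the finite words in $J$ lexicographically, with each word before its extensions. Label a word by the union of the labels of its letters, and let $I_s$ consist of the words whose label is contained in $s$. The cube of $J$ is $(E(I_s))_{s\subseteq n}$, and a \emph{word cube} is a cube isomorphic to one of these. A tuple is bounded if it has a support using a bounded set of letters. An isomorphism is bounded if it and its inverse preserve bounded tuples.

If $i$ occurs in the label of $w$, the $i$-\emph{root} of $w$ is its shortest prefix with $i$ in the label. The extensions of an $i$-root form a convex set, called an $i$-\emph{run}. From now on supports are closed under roots. The $n$-\emph{pattern} of a tuple also records the labels and the $i$-roots for $i\leq n$.
\end{con}

\begin{lem}[Homogeneity]\label{homog}\
\begin{enumerate}
\item Bounded tuples with the same $n$-pattern, in the cubes of any two $n$-alphabets, correspond under a bounded isomorphism.
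\item For two word $(n+1)$-cubes, every isomorphism between the faces omitting $n+1$ extends to the cubes.
\item Every small tuple in the cube of an alphabet is sent to a bounded tuple by some automorphism.
\end{enumerate}
\end{lem}
\begin{proof}
In Steps 1--4 all tuples and isomorphisms are bounded. Say that two tuples have the same $n$-\emph{type} if they correspond under an isomorphism of $n$-cubes. We prove (1) by induction on $n$, together with the following symmetry.
\begin{quote}
(S) Suppose that for every small linear order $Y$ there is a bounded family $(a_y)_{y\in Y}$ whose increasing pairs have one fixed $n$-pattern. Then $a_ya_{y'}$ and $a_{y'}a_y$ have the same $n$-type.
\end{quote}
For $n=0$, item (1) follows from Thm. \ref{purity}(2). If (S) failed for $\sigma$-tuples, an order with more than $2^\sigma$ points and a dense subset of cardinality $2^\sigma$ would contradict Thm. \ref{purity}(4). Assume (1) and (S) for $n$.

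\emph{Step 1: two consequences.} By (1), $n$-types can be computed in a special alphabet. By back and forth, two small patterns have the same $n$-type exactly when, for each $\tau<\chi$, their tuples are $L_{\infty,\tau}$-equivalent in the cube of a $\tau^+$-saturated labelled order. For each length these equivalences stabilize below $\chi$. So Rem. \ref{anytype} applies to $n$-types. Since (A1) and (A2) put every bounded set in a bounded $\theta$-dense one, we obtain \emph{tameness}: for each $\sigma$ there is $\theta$ such that the $n$-types of $\sigma$-tuples over the cube of such a set are determined by their restrictions to $\theta$-tuples.

Next let $R$ be a support. The \emph{slot} of a word outside $R$ consists of its cut in $R$ and those of its $i$-roots, $i\leq n$, which lie in $R$. A \emph{block} is a set $U$ of words in one slot such that $R\cup U$ is closed under these roots. Let $zx$ be a shortest word of $U$, with last letter $x$. If $y$ is a letter with empty label immediately to the left of $x$, then $w\mapsto zyw$ copies $U$ into the same slot and preserves its $n$-pattern over $R$. So a slot containing a block has room for any small ordered family of consecutive blocks. We deduce:
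\begin{quote}
$(*)$ Suppose that, outside $R$, the supports of $a$ and $c$ have at most one block each in every slot. The $n$-type of $ac$ is the same whether the block of $a$ precedes that of $c$ in every slot, or follows it in every slot.
\end{quote}
Indeed, put $Y$ consecutive copies of the two blocks in each slot, and apply (S) to the resulting tuples $a_yc_y$.

\emph{Step 2: shadows.} View the cube of an $(n+1)$-alphabet as an inclusion $A\subseteq B$ of $n$-cubes. The cube $A$ uses the letters whose labels omit $n+1$, and the cube $B$ uses all letters with $n+1$ erased from the labels. By (1) the inclusion preserves $n$-types. For $a\subseteq B$, let $p_a$ assign to each tuple $c\subseteq A$ the $n$-type of $ac$.

Let $S$ support $a$ and let $\theta\geq|S|$. Choose an order embedding $x\mapsto\bar x$ of the letters of $S$ into $J$ which deletes $n+1$ from their labels. For each $(n+1)$-root $zx\in S$, choose an increasing sequence $(y_\xi)_{\xi<\theta^+}$ of letters with empty label immediately to the left of $x$. Send each $w\in S$ in the run of $zx$ to $zy_\xi\bar w$, and fix the words of $S$ whose labels omit $n+1$. This gives a copy $a^\xi\subseteq A$ of $a$. Call $(a^\xi)_{\xi<\theta^+}$ a \emph{shadow} of $a$. Its $n$-pattern depends only on the $(n+1)$-pattern of $a$.

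Let $c\subseteq A$ be a $\theta$-tuple. For all but $\theta$ many $\xi$, no word in its support extends any $zy_\xi$. Then $ac$ and $a^\xi c$ differ by moving each run past the words of $c$ between it and its copy. Apply $(*)$, putting into $R$ all the other words together with words of $A$ which separate the runs. We obtain
\begin{equation}\label{shadow}
p_a(c)\text{ is the $n$-type of }a^\xi c\text{ for all but $\theta$ many }\xi.
\end{equation}
In particular, $p_a(c)$ depends only on the $n$-type of $c$ over the shadow.

\emph{Step 3: extension.} Let $A\subseteq B$ and $A'\subseteq B'$ be two such cubes. Let $f:A\cong A'$ transport $p_a$ to $p_{a'}$, and let $b\subseteq B$. We find $b'\subseteq B'$ such that $p_{a'b'}$ is the transport $p$ of $p_{ab}$.

Let $\theta$ be given by tameness for the length of $ab$. Choose a support $S'$ of $a'$ which is closed under prefixes and contains a word of $A'$ between any two of its $(n+1)$-runs. Take $J_1$ as in (A2) for $\theta^+$, containing the letters of $S'$ and those of the image under $f$ of a shadow of $ab$. Let $T$ be the set of words of $A'$ with letters in $J_1$. By hypothesis we can choose $b'$ such that $p_{a'b'}$ and $p$ agree on $E(T)$.

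Divide the part of the support of $b'$ outside $T\cup S'$ into blocks, according to their slots over $T\cup S'$. Replace each block by a copy as in Step 1, now using a letter $y$ with label $\{n+1\}$. The $n$-pattern over $T\cup S'$ is unchanged, and all the new words lie in $(n+1)$-runs.

Let $R\subseteq T$ have cardinality at most $\theta$ and contain the words of the support of $a'b'$ whose labels omit $n+1$. Include in $R$ a word of $T$ between any two of the runs of this support whenever there is one. Each slot of $R$ then contains at most three of these runs: at most one which meets $S'$, and at most one on either side of it.

By (A2), move a shadow of $a'b'$ into $T$ over $R$. The moved shadow still satisfies \eqref{shadow}. Indeed, by three applications of $(*)$ we may move the first, second and third run of every slot to its left end without changing the $n$-type over $c$. The same is true for each copy which the support of $c$ does not enter, and the resulting patterns agree.

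Thus on $\theta$-tuples $c$, both $p(c)$ and $p_{a'b'}(c)$ depend only on the $n$-type of $c$ over a subset of $E(T)$ of cardinality $\theta^+$. By (A2) that type is realized in $E(T)$. So $p$ and $p_{a'b'}$ agree on $\theta$-tuples. The restriction of $p$ to any bounded set is realized in $B'$, so tameness gives $p=p_{a'b'}$.

\emph{Step 4: the induction.} By Step 3 and back and forth, an isomorphism $f:A\cong A'$ which transports $p_a$ to $p_{a'}$ extends to $B\cong B'$ with $a\mapsto a'$. Suppose that sufficiently long shadows of $a$ and $a'$ have the same $n$-type. An isomorphism $f$ matching them transports $p_a$ to $p_{a'}$, by \eqref{shadow} and tameness. So $a$ and $a'$ have the same $(n+1)$-type. This proves (1) for $n+1$.

To prove (S), take a simultaneous shadow of the whole family $(a_y)$. Apply (S) for $n$ to the tuples $(a^\xi_y)_\xi$, keeping only a fixed sufficiently long initial segment of the indices $\xi$. Then $a_ya_{y'}$ and $a_{y'}a_y$ have shadows of the same $n$-type, as required.

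\emph{Step 5: arbitrary small tuples.} We now allow all small tuples and all isomorphisms, and prove by induction on $n$:
\begin{quote}
(W) For each $\sigma<\chi$ there is $\tau<\chi$ such that $\sigma$-tuples with the same $n$-pattern, in the cubes of $\tau$-wide alphabets, correspond under an isomorphism.
\end{quote}
For $n=0$ this is Thm. \ref{purity}. Assume it for $n$. By (1), every cube is boundedly isomorphic to each of the wide ones in Rem. \ref{wide}. So an automorphism moves any small tuple to a bounded one, over any given bounded tuple. This proves (3) for $n$. It also shows, by back and forth, that bounded tuples which correspond under some isomorphism correspond under a bounded one. We may therefore define the $n$-type of any small tuple by arbitrary isomorphisms. Tameness carries over, by moving the parameters to a bounded set.

Now repeat Steps 2--4 for small tuples. The assertions that $A\subseteq B$ preserves $n$-types and that the extension in Step 3 exists are invariant under isomorphism. So for tuples of a given length we may assume, by (1), that both alphabets are as wide as we like.

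Use letters immediately to the right instead of the left, and obtain $J_1$, of cardinality $2^{\theta^+}$, by closing off instead of by (A2). Before the final appeal to tameness, every tuple and support in these steps has cardinality at most $2^{\theta^+}$. In a sufficiently wide alphabet, the letters needed for such supports exist, and their $n$-patterns determine their $n$-types by (W). So the arguments apply unchanged. Step 4 gives (W) for $n+1$, and its first sentence, for empty tuples, gives (2).
\end{proof}

\subsection{Uniqueness of cubes}\label{tcubes}

\begin{prop}\label{wordcubes}
Every isomorphism between the boundaries of two word $n$-cubes extends to the tops.
\end{prop}
\begin{proof}
For $n\leq1$ this is contained in Lem. \ref{homog}. Assume it up to $n\geq1$, and consider dimension $n+1$. By Lem. \ref{homog} we may assume that both cubes are the cube $A\subseteq B$ of a special alphabet, and that the given map is the identity on $A$. What remains is an automorphism $f$ of the boundary $\partial B$ over $\partial A$.

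The boundary of the $(n+1)$-cube is tame by Lem. \ref{tame}, and its supports avoid the convex set of words which begin with a given letter of full label. So by Lem. \ref{extension} it suffices to show that $\tp(a,d)=\tp(a,fd)$ for $\sigma$-tuples $a\subseteq A$ and $d\subseteq\partial B$, for all $\sigma<\chi$. Suppose this fails. By Lem. \ref{homog}(3) we may assume that $a$, $d$ and $fd$ are bounded.

Let $\rho<\chi$ be a strong limit of cofinality greater than $\sigma$. Take a special order labelled by the pairs $(s,j)$ with $s\subseteq n$ and $j<\rho$. For $1\leq i\leq\rho$, let $A^i$ be the $n$-cube of the letters with $j<i$. This is a continuous chain of word cubes, and each $A^i\subseteq A^{i+1}$ is the cube of a special $(n+1)$-alphabet. Identify $A\subseteq B$ with $A^1\subseteq A^2$. These alphabets are all isomorphic over the letters supporting $a$. So we get automorphisms $f_i$ of $\partial A^{i+1}$ over $\partial A^i$, and tuples $d_i$, with $\tp(a,d_i)\neq\tp(a,f_id_i)$.

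For each binary sequence $\eta$ indexed by $[1,i)$ we define an automorphism $h_\eta$ of $\partial A^i$, starting with the identity and taking colimits at limits. By the induction hypothesis $h_\eta$ extends, vertex by vertex, to an automorphism $h_{\eta0}$ of $\partial A^{i+1}$. Put $h_{\eta1}=h_{\eta0}f_i$.

At level $\rho$, extend each $h_\eta$ to the top of $A^\rho$, again by the induction hypothesis. If two branches separate at a node $\zeta$ of level $i$, their images of $a$ have different types over $h_{\zeta1}(d_i)$. We obtain $2^\rho$ types of $\sigma$-tuples over a set of cardinality $\rho=\rho^\sigma$, contradicting Thm. \ref{purity}(4).
\end{proof}

\begin{proof}[Proof of Thm. \ref{cubes}]
We define $\Phi$ on finite orders so that each $(\Phi(v))_{v\subseteq u}$ is a word cube. Suppose that it is defined on orders with fewer than $n$ points. The resulting boundary of an $n$-cube is isomorphic to that of a word cube, by Prop. \ref{wordcubes} applied vertex by vertex. Let $\Phi(n)$ be the top of that cube. Extend $\Phi$ by directed colimits.

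The two middle vertices of a word square are distinct, because $E$ is faithful. So $\Phi$ is faithful, and $\Phi(J)\neq\Phi(I)$ for $J\subsetneq I$. It follows that $|\Phi(I)|=\|I\|$.

Let $|K|\leq\chi$. Choose an order $J=\bigcup J^k$ labelled by the finite subsets of $K$, where $J^{k+1}$ is $|J^k|^+$-saturated for a small set of labels and these sets increase to exhaust all labels. For $S\subseteq K$, let $I_S$ be the set of words with label contained in $S$. By Prop. \ref{wordcubes}, the diagrams $S\mapsto\Phi(S)$ and $S\mapsto E(I_S)$ are isomorphic on finite subsets of $K$, and hence on all subsets.

Given a strict cube $(S_s)$ in $K$, keep the letters whose label $u$ lies in $S_n$, and relabel them by $\{i:u\not\subseteq S_{n\setminus\{i\}}\}$. All labels occur, by strictness, and we obtain an $n$-alphabet. So $(\Phi(S_s))$ is a word cube. This proves the theorem in size $\chi$.

For size $\nu>\chi$ we induct on $\nu$, for all $n$ simultaneously. Exhaust $S_n$ and $S'_n$ by continuous chains $K_\alpha,K'_\alpha$ of cardinality $\chi+|\alpha|$, whose traces on the boundaries are matched by the given isomorphism. Arrange that the traces form strict cubes, and that the traces on the bottoms increase strictly and have cardinality $\chi+|\alpha|$. Extending the isomorphism to $\Phi(K_0)$ is an $n$-dimensional problem of smaller size. Extending it from $\Phi(K_\alpha)$ to $\Phi(K_{\alpha+1})$ is an $(n+1)$-dimensional problem of smaller size. At limits take colimits.
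\end{proof}

\subsection{Amalgamation}\label{tap}

\begin{proof}[Proof of Thm. \ref{ap}]
Call $f:\Phi(I)\to B$ \emph{reversible} if some arrow $B\to\Phi(I+P)$ composes with it to the inclusion. Taking a support of the image of $B$ then shows that $\|I\|\leq|B|$.

We prove the theorem for objects of size at most $\nu$, by induction on $\nu$. This also covers arrows from such objects into larger standard objects, because their images have supports of cardinality at most $\nu$. For $\nu=\chi$ the theorem follows from Lem. \ref{extension}, applied to the bottom of a word $1$-cube.

Let $\nu>\chi$. It suffices to show that all arrows between standard objects of size $\nu$ are reversible. Indeed, repeated reversal then gives a chain $A\to B\to A_1\to B_1\to\cdots$ in size $\nu$ with free steps along the $A$'s and along the $B$'s. Its colimit is a free extension of both $A$ and $B$.

So let $f:\Phi(I)\to B$ with $|I|=\nu$. Write $I$ as the union of a continuous chain $(I_\alpha)_{\alpha<\nu}$ of smaller sets, with $I_0=\emptyset$. We construct a continuous chain of blueprints $\Psi_\alpha$ with $B\subseteq\Psi_0(\emptyset)$, and compatible natural transformations
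\[g_\alpha:\Phi(I_\alpha+-)\to\Psi_\alpha\]
which agree with $f$ at the empty order. By the case of size $\chi$, there is an arrow $B\to\Phi(P)$ over $\Phi(\emptyset)$. Take $\Psi_0=\Phi(P+-)$.

For the successor step, by Lem. \ref{extract} it is enough to solve the problem at each ordinal $\Theta$ separately. Take cardinals $\Theta_2>\Theta_1>|\Theta|+\nu$, with $\Theta_2$ so large that purity of $g_\alpha$ at $\Theta_2$ gives an arrow
\[r:\Psi_\alpha(\Theta_1)\to\Phi(I_\alpha+\Theta_2)\]
over $\Phi(I_\alpha+\Theta_1)$. By the induction hypothesis, the restriction of $rf$ to $\Phi(I_{\alpha+1})$ extends to an isomorphism $\Phi(I_{\alpha+1}+P')\cong\Phi(I_\alpha+P)$ for some $P\subseteq\Theta_2$ with $|P|\leq\nu$. Choose $Y\subseteq\Theta_1\setminus P$ of order type $\Theta$. By Cor. \ref{adding}(2), this isomorphism extends over $\Phi(I_\alpha+Y)$. Together with $r$, it amalgamates $\Phi(I_{\alpha+1}+Y)$ and $\Psi_\alpha(Y)$ over $\Phi(I_{\alpha+1})$ and $\Phi(I_\alpha+Y)$, as required.

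In the limit we get a natural transformation $\Phi(I+-)\to\Psi_\nu$ extending $f$. Its purity at a sufficiently large order maps $B$ into some $\Phi(I+P)$ over $\Phi(I)$.
\end{proof}

\section{Final remarks and open problems}

\begin{rem}[The role of the square principle]
We have not proved Thm. \ref{main} in ZFC. The extra hypothesis enters only in Step 3 of Thm. \ref{continuity}, which is applied to $\ca$ and to the categories $\ck_n$. It excludes the possibility that an extension is independent from every stage of a chain but depends on the colimit. A counterexample to eventual categoricity with monic arrows would have to exhibit this behaviour in one of these categories, and would imply that $\square_\rho$ fails for all sufficiently large $\rho$.
\end{rem}

\begin{question}\
\begin{enumerate}
\item Is Thm. \ref{continuity} provable in ZFC?
\item Under $V=L$, can the assumption that all arrows are monomorphisms be removed from Thm. \ref{main}?
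\item Can $H(\mu)$ be bounded explicitly?
\end{enumerate}
\end{question}

\end{document}
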